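\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\calc}{\mathcal C}
\newcommand{\calf}{\mathcal F}
\newcommand{\calq}{\mathcal Q}
\newcommand{\calt}{\mathcal T}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{estimate}[thm]{Estimate}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Lipschitz vector fields with directions on a curve]
{$L^2$ estimates for Hilbert transforms along Lipschitz vector fields with directions on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stein's conjecture on the Hilbert transform along a Lipschitz vector field was recently proved in the plane. We prove it in $\R^n$, for every $n$, for all Lipschitz fields whose directions lie on a real-analytic curve, for example on the light cone. The field may depend on all variables, and its lines need not satisfy any curvature condition. The proof is an induction on the degree of osculating curves. It starts from the planar theorem and uses Carleson's theorem at each step. For the maximal operator of Zygmund's conjecture along the same fields we obtain a bound with a doubly logarithmic loss.
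\end{abstract}

\maketitle

\section{Introduction}

For a vector field $v\colon\R^n\to S^{n-1}$ and $0<\epsilon<a$, consider the operators
\begin{align*}
H_v^{\epsilon,a}f(p)&=\int_{\epsilon<|t|<a}f(p-tv(p))\,\frac{dt}{t},\\
M_v^{\epsilon,a}f(p)&=\sup_{\epsilon\le r\le a}\frac1{2r}\int_{-r}^{r}|f(p-tv(p))|\,dt .
\end{align*}
The conjectures of Stein and Zygmund ask for bounds on these operators, uniform in $\epsilon$, when $v$ is Lipschitz and $a$ is a small multiple of $1/\Lip(v)$. By an \emph{analytic arc} we mean the image of a compact interval under an injective real-analytic map with non-vanishing derivative. Our main result is the following.

\begin{thm}\label{main}
Let $n\ge2$ and let $\Gamma\subset S^{n-1}$ be a finite union of analytic arcs. There are constants $c,C>0$, depending only on $\Gamma$, such that
\[
\|H_v^{\epsilon,a}f\|_2\le C\|f\|_2
\]
for every Lipschitz field $v\colon\R^n\to\Gamma$ and all $0<\epsilon<a$ with $a\Lip(v)\le c$.
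\end{thm}

For Schwartz functions we may let $\epsilon\to0$, so the principal value operator extends boundedly to $L^2(\R^n)$. The case $n=2$ is the theorem of \cite{O}, which is an input to our proof. The simplest new case is the circle of light rays $(1,\cos s,\sin s)/\sqrt2$ in $\R^3$.

For the maximal operator we fall short of a uniform bound. The trivial estimate is $(\log(2a/\epsilon))^{1/2}$, and we improve it as follows.

\begin{thm}\label{maximal}
Under the assumptions of Theorem \ref{main},
\[
\|M_v^{\epsilon,a}f\|_2\le C\big(\log\log(20a/\epsilon)\big)^{3/2}\|f\|_2 .
\]
Consequently, if $\int|\widehat f(\xi)|^2(\log\log(20+|\xi|))^{\alpha}\,d\xi<\infty$ for some $\alpha>3$, then for almost every $p$
\[
\lim_{r\to0}\frac1{2r}\int_{-r}^rf(p-tv(p))\,dt=f(p).
\]
\end{thm}

Both theorems follow from a statement about slope fields. By dilation we may take $a=1$. It is enough to estimate the operators on the set where $v$ belongs to one short arc of $\Gamma$. After a rotation, this arc consists of the unit vectors in the directions $(1,\gamma(s))$, $s\in I$. Here $I$ is a compact interval, $\gamma\colon I\to\R^d$ is real-analytic, $d=n-1$, and $s$ is a Lipschitz function of the unit vector. On the set in question, $v$ thus points in the direction $(1,\gamma(\theta))$ for a function $\theta$ with $\Lip(\theta)\lesssim\Lip(v)$. We extend $\theta$ to a function $\R^n\to I$ with the same Lipschitz constant. This leads to the operators
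\begin{equation}\label{T}
T_Kf(x,y)=\int f\big(x-t,\,y-t\gamma(\theta(x,y))\big)K(t)\,dt,\qquad (x,y)\in\R\times\R^d .
\end{equation}
From now on $\theta$ need only be Borel measurable and Lipschitz in $y$. We write $\Lip_y(\theta)$ for its Lipschitz constant in $y$.

If $b\colon\R^{1+d}\to\R^d$ satisfies $\Lip_y(b)\le1/2$ and $|t|\le1$, then $y\mapsto y-tb(x,y)$ is a bi-Lipschitz bijection with Jacobian at least $2^{-d}$. Hence
\begin{equation}\label{fixedt}
\|f(x-t,y-tb(x,y))\|_{L^2(dx\,dy)}\le2^{d/2}\|f\|_2 .
\end{equation}
Replacing $v$ by $(1,\gamma(\theta))$ multiplies the limits of integration in $H_v^{\epsilon,1}$ by a variable factor between $1/C$ and $1$. The resulting error involves only $\epsilon/C<|t|<\epsilon$ and $1/C<|t|<1$, so it is bounded on $L^2$ by \eqref{fixedt} and Minkowski's inequality. Theorem \ref{main} is therefore a statement about \eqref{T} with the kernel
\[
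K_\epsilon(t)=t^{-1}\one_{\epsilon<|t|<1}.
\]

We call a function $K\in L^1(\R)$ supported in $[-1,1]$ \emph{admissible} if, for all $t,\sigma\ne0$ and $\tau\ge0$,
\begin{gather}
|K(t)|\le|t|^{-1},\qquad|\widehat K'(\sigma)|\le|\sigma|^{-1},\label{K1}\\
\big|(K\one_{|t|>\tau})^{\wedge}(\sigma)\big|\le\min\big(1,(\tau|\sigma|)^{-1}\big),\label{K2}
\end{gather}
and if the Carleson operator
\begin{equation}\label{K3}
\calc_Kh(x)=\sup_{N\in\R,\ \tau>0}\Big|\int_{|t|\le\tau}h(x-t)e^{iNt}K(t)\,dt\Big|
\end{equation}
has norm at most $1$ on $L^2(\R)$.

Fix the absolute constant $L_*=a_*/2$, with $a_*$ as in Theorem \ref{planar} below. Let $B(K)$ be the supremum of the $L^2(\R^2)$ norms of the planar operators
\[
f\mapsto\int f(x-t,y-tu(x,y))K(t)\,dt
\]
over all measurable $u\colon\R^2\to[-1,1]$ with $\Lip_y(u)\le L_*$. The next theorem transfers planar bounds to all analytic curves of directions.

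\begin{thm}\label{transfer}
Let $\gamma\colon I\to\R^d$ be real-analytic on a compact interval. There are $L,C>0$, depending only on $\gamma$, such that
\[
\|T_Kf\|_2\le C\,(1+B(K))\,\|f\|_2
\]
for every admissible $K$ and every $\theta\colon\R^{1+d}\to I$ with $\Lip_y(\theta)\le L$.
\end{thm}

\subsection{Remarks and related work}

Bateman and Thiele \cite{BT}, building on \cite{B}, proved $L^p$ bounds for $p>3/2$ when a planar field depends on one variable only. Their case $p=2$ follows from Carleson's theorem by a partial Fourier transform, an observation that goes back to Coifman and El Kohen. Lacey and Li \cite{LL1,LL2} proved single annulus estimates and a conditional form of Stein's conjecture. Guo \cite{G} treated fields that are constant along Lipschitz curves, and Guo and Thiele \cite{GT} treated a lacunary model. Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ} reduced the planar $L^2$ problem to a single frequency band. The planar conjecture was then settled in a preprint of OpenAI \cite[Theorem 1.1]{O}, in the following form.

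\begin{thm}[\cite{O}]\label{planar}
There are absolute constants $a_*\in(0,1/2)$ and $C_*$ such that $\|H_v^{\epsilon,a_*}f\|_2\le C_*\|f\|_2$ for every $v\colon\R^2\to S^1$ with $\Lip(v)\le1$, every $0<\epsilon<a_*$, and every Schwartz function $f$.
\end{thm}

Our second input is the theorem of Carleson \cite{C}, extended to singular integrals by Sj\"olin \cite{Sj}. The version below is a special case of the main theorem of \cite{ZK}.

\begin{thm}\label{carleson}
Suppose that $|K(t)|\le|t|^{-1}$ and $|K'(t)|\le|t|^{-2}$ for $t\ne0$, and that principal value convolution with $K$ has norm at most $1$ on $L^2(\R)$. Then, with an absolute constant,
\[
\Big\|\sup_{N\in\R}\ \sup_{0<r<r'}\Big|\int_{r<|t|<r'}h(x-t)e^{iNt}K(t)\,dt\Big|\Big\|_{L^2(dx)}\lesssim\|h\|_2 .
\]
\end{thm}

Much less is known in dimensions $n\ge3$. Christ, Nagel, Stein and Wainger \cite{CNSW} cover smooth fields under a curvature condition. Stein and Street \cite{SS} cover real-analytic fields, extending the planar maximal theorem of Bourgain \cite{Bo}. In these results the constants depend on more than the Lipschitz norm. In Theorem \ref{main} the \emph{range} of the field is analytic, while the field itself is merely Lipschitz. Some regularity of the field is needed, because the maximal Hilbert transform over an infinite set of directions is unbounded \cite{LMP}.

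Di Plinio and Parissis \cite{DP2} recently studied averages with directions on an algebraic curve. They proved differentiation along every measurable field with values in the curve for functions in $H^s$, $s>0$. For Lipschitz fields, Theorem \ref{maximal} lowers this to doubly logarithmic regularity. The survey \cite{DP1} describes the wider subject.

Several tools in the proof are borrowed. The reduction to a frequency band is that of \cite{DGTZ}, and we carry it out with a commutator as in \cite{O}. The lifting in Lemma \ref{affine} is the classical method of descent \cite[Chapter XI]{St}. Approximation of a curve by model curves on short intervals is familiar from Pramanik and Seeger \cite{PS}. The main new step is Estimate \ref{short}, together with the choice of truncation behind it. Once the parameter $\theta$ has been discretized at a suitable scale and a harmless part of the kernel has been removed, each small cube of frequencies sees only a one-variable vector field.

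\begin{rem}\label{limits}
We do not prove Stein's conjecture for general fields in $\R^n$, and we make no claim about the Hilbert transform for $p\ne2$. Our argument uses that a hyperplane not containing an analytic arc meets it in boundedly many points, and this has no analogue for a surface of directions. General fields also bring new phenomena. For the field $(1,2x,w(x,y))$ in $\R^3$, the substitution $y\mapsto y-x^2$ and a Fourier transform in the third variable lead to a linearization of
\[
\sup_N\Big|\int f(x-t,y-t^2)e^{iNt}\,\frac{dt}t\Big| .
\]
This is the quadratically resonant Carleson--Radon transform posed as Problem~1 in \cite{HL}.
\end{rem}

Section \ref{reduction} reduces Theorems \ref{main} and \ref{transfer} to one inductive estimate on a frequency band, Theorem \ref{band}. Section \ref{construction} constructs the frequency sets and the reference directions used for that estimate. Section \ref{outline} splits the operator into four parts and lists a bound for each, and Section \ref{proofs} proves these bounds. Theorem \ref{maximal} is proved in Section \ref{maxsection}.

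The notation $A\lesssim A'$ means $A\le CA'$, where $C$ may depend on the curve but not on $\theta$, $K$, $\epsilon$ or the frequency. We write $\xi=(\xi_0,\eta)$ for the variable dual to $p=(x,y)$, and $\calf_y$ for the Fourier transform in $y$. The Fourier transform has kernel $e^{-ip\cdot\xi}$. The \emph{vertical spectrum} of $f$ is the projection of the support of $\widehat f$ to the $\eta$ variable.

\section{Reduction to estimates for a single frequency band}\label{reduction}

\subsection{The planar estimate for slope fields}

The kernels $K_\epsilon$ are admissible after multiplication by an absolute constant. Indeed, $\widehat{K_\epsilon}'(\sigma)=-i\int_{\epsilon<|t|<1}e^{-it\sigma}dt$, which gives \eqref{K1}. The bound \eqref{K2} follows from the boundedness of the sine integral and an integration by parts. The operator \eqref{K3} is controlled by Theorem \ref{carleson} for the kernel $1/t$. So Theorem \ref{main} follows from Theorem \ref{transfer} and the next lemma.

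\begin{lemma}\label{slope}
We have $B(K_\epsilon)\lesssim1$ uniformly in $\epsilon$.
\end{lemma}

\begin{proof}
Let $|u|\le1$ and $\Lip_y(u)\le L_*$. Mollification in $x$ preserves these bounds. By Fatou's lemma, applied for a fixed Schwartz function, we may therefore assume that $u$ is Lipschitz in $x$ with some finite constant.

Replacing $u(x,y)$ by $\lambda u(x,y/\lambda)$ does not change the operator norm. For small $\lambda$, the new function has full Lipschitz constant at most $2L_*=a_*$. The same then holds for the unit field $v$ in the direction $(1,u)$. After a dilation, Theorem \ref{planar} bounds $H_v^{\epsilon,1}$. The change in the limits of integration is handled by \eqref{fixedt}, as in the introduction.
\end{proof}

\subsection{Reduction to nondegenerate curves}

Call a curve \emph{good} if the conclusion of Theorem \ref{transfer} holds for it. The curve $s\mapsto s$ on $[-1,1]$ is good by the definition of $B(K)$.

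We will often \emph{clip} $\theta$ to a closed interval $J$, which means composing it with the nearest point map onto $J$. This does not increase $\Lip_y(\theta)$, and it does not change $T_Kf$ on the set $\{\theta\in J\}$. In particular, a curve is good if it is good on each of finitely many closed intervals covering $I$.

\begin{lemma}\label{affine}
Let $\gamma\colon I\to\R^k$ be good with constants $L$ and $C$. Let $A\colon\R^k\to\R^d$ be linear and let $b\in\R^d$. Then $A\gamma+b$ is good with constants $L/(1+\|A\|)$ and $C$.
\end{lemma}

\begin{proof}
The shear $(x,y)\mapsto(x,y+xb)$ reduces us to $b=0$. Let $f$ be continuous with compact support, let $R>0$, and put $R'=R+\sup|\gamma|$. For $y\in\R^d$ define functions on $\R\times\R^k$ by
\[
\theta_y(x,Y)=\theta(x,y+AY),\qquad f_y(x,Y)=f(x,y+AY)\one_{|Y|\le R'}.
\]
For $|Y|\le R$, the operator associated with $\gamma$ and $\theta_y$, applied to $f_y$, takes the value $T_Kf(x,y+AY)$ at $(x,Y)$. Here $T_K$ is associated with $A\gamma$ and $\theta$. Apply the bound for $\gamma$, square, and integrate in $y$. This gives
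\[
R^k\|T_Kf\|_2^2\le C^2(1+B(K))^2(R')^k\|f\|_2^2 .
\]
Now let $R\to\infty$.
\end{proof}

A curve $\gamma\colon I\to\R^d$ is \emph{nondegenerate} if $\gamma'(s),\dots,\gamma^{(d)}(s)$ are linearly independent for every $s\in I$. The model example is the moment curve
\[
\gamma_d(s)=(s,s^2,\dots,s^d),\qquad s\in[-1,1].
\]

\begin{lemma}\label{lift}
Near each point of $I$, a real-analytic curve is an affine image of a nondegenerate real-analytic curve in some $\R^D$ with $D\ge2$.
\end{lemma}

\begin{proof}
Take the point to be $s=0$. Consider the span of $1,s,s^2$ and the components of the curve. This is a finite-dimensional space of analytic functions, so it has a basis whose elements vanish to distinct finite orders at $0$. Let $D$ be the largest of these orders, and adjoin the monomials of the missing orders below $D$. The enlarged space has a basis $1,g_1,\dots,g_D$ in which $g_i$ vanishes to order exactly $i$. The curve $g=(g_1,\dots,g_D)$ is nondegenerate near $0$, and the given curve is an affine image of $g$.
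\end{proof}

Theorem \ref{transfer} now follows from this inductive claim:
\begin{equation}\label{claim}
\begin{minipage}{0.82\textwidth}
\emph{If $d\ge2$ and $\gamma_{d-1}$ is good, then every nondegenerate real-analytic curve in $\R^d$ is good.}
\end{minipage}
\end{equation}
Indeed, $\gamma_1$ is good, so the claim shows that all moment curves are good. It then covers all nondegenerate analytic curves in dimensions $d\geq 2$, and Lemmas \ref{affine} and \ref{lift} give the general case.

In proving \eqref{claim} we may subdivide $I$. So we assume that $|I|\le1$ and that, for some $c_0>0$ and all $s,s'\in I$ and $\eta\in\R^d$,
\begin{equation}\label{nondeg}
\max_{1\le i\le d}|\eta\cdot\gamma^{(i)}(s)|\ge c_0|\eta|,\qquad|\gamma^{(d)}(s)-\gamma^{(d)}(s')|\le c_0/2 .
\end{equation}

\subsection{Littlewood--Paley decomposition}

Let $\Delta_k$, $k\ge0$, be a standard smooth Littlewood--Paley decomposition in $y$. The multiplier of $\Delta_0$ is supported in $|\eta|\le2$, and that of $\Delta_k$ in $2^{k-1}\le|\eta|\le2^{k+1}$ for $k\ge1$.

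We use the commutator theorem of Calder\'on \cite{Ca} in the form given by Coifman and Meyer \cite{CM}. If $|\partial^\alpha m(\eta)|\le C_\alpha(1+|\eta|)^{-|\alpha|}$ for all $\alpha$, and $\beta\colon\R^d\to\R$ is Lipschitz, then
\begin{equation}\label{calderon}
\|[\beta,m(D)]\partial_jh\|_2\lesssim\Lip(\beta)\|h\|_2 ,
\end{equation}
with a constant depending on finitely many $C_\alpha$.

\begin{lemma}\label{LP}
Let $d\ge1$, let $K$ be admissible, and suppose $\Lip_y(\gamma\circ\theta)\le1/2$. Then
\[
\|T_Kf\|_2^2\lesssim\|f\|_2^2+\sum_{k\ge0}\|T_K\Delta_kf\|_2^2 .
\]
\end{lemma}

\begin{proof}
Fix $x$ and put $b(y)=\gamma(\theta(x,y))$. For $|t|\le1$ let $\Phi_t(y)=y-tb(y)$ and $C_th=h\circ\Phi_t$. We claim that
\begin{equation}\label{commutator}
\sum_k\|[\Delta_k,C_t]h\|_{L^2(\R^d)}^2\lesssim t^2\|h\|_{L^2(\R^d)}^2 .
\end{equation}
Under mollification of $b$ the operators $C_t$ converge strongly, so we may assume that $b$ is smooth with bounded derivatives. Then $\partial_tC_t=C_tX_t$, where $X_t=b_t\cdot\nabla$ and $b_t=-b\circ\Phi_t^{-1}$ has Lipschitz constant at most $1$. For any finite sum $m(D)=\sum\pm\Delta_k$ we have
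\[
\partial_t\big(C_t\,m(D)\,C_t^{-1}\big)=C_t\,[X_t,m(D)]\,C_t^{-1}.
\]
The right side is bounded on $L^2$ by \eqref{calderon}, uniformly in the signs. Integration in $t$ gives $\|[m(D),C_t]\|_{2\to2}\lesssim|t|$. Averaging over the signs yields \eqref{commutator}.

Now apply \eqref{commutator} to $h=f(x-t,\cdot)$. Since $\int|tK(t)|\,dt\le2$, Minkowski's inequality gives
\[
\sum_k\|\Delta_kT_Kf-T_K\Delta_kf\|_2^2\lesssim\|f\|_2^2 .
\]
The lemma follows because $\|g\|_2^2\lesssim\sum_k\|\Delta_kg\|_2^2$ for every $g$.
\end{proof}

The claim \eqref{claim} has been reduced to the following theorem.

\begin{thm}\label{band}
Let $d\ge2$ and suppose that $\gamma_{d-1}$ is good. Let $\gamma\colon I\to\R^d$ be real-analytic, with $|I|\le1$, and satisfy \eqref{nondeg}. There is $L>0$ such that for $\Lip_y(\theta)\le L$, admissible $K$, and $k\ge0$,
\[
\|T_Kf\|_2\lesssim(1+B(K))\|f\|_2
\]
whenever the vertical spectrum of $f$ lies in the support of the multiplier of $\Delta_k$.
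\end{thm}

\section{Construction of the sets $\Omega_V$ and the centers $z_\omega$}\label{construction}

In this section and the next two, $\gamma$ is as in Theorem \ref{band}. Put
\[
\Lambda=2^k,\qquad\rho=\Lambda^{-1/d}.
\]
Partition $I$ into consecutive intervals $V$ of length $\rho$, the last of which may be shorter. Choose a point $s_V$ in each of them. For a frequency $\xi=(\xi_0,\eta)$ write
\[
h_\xi(s)=\xi_0+\eta\cdot\gamma(s).
\]
Let $T_s$ be the operator \eqref{T} with the constant parameter $\theta=s$. It is the Fourier multiplier with symbol $\widehat K(h_\xi(s))$.

\subsection{Construction of the sets $\Omega_V$}

The symbol $\widehat K(h_\xi(s))$ can change quickly in $s$ only near the zeros of $h_\xi$. To measure the closeness of $V$ to these zeros, define for $\eta\ne0$
\[
q_V(\xi)=\sup_{s\in V}\ \max_{1\le i\le d}\frac{\rho^i|h_\xi^{(i)}(s)|}{|h_\xi(s)|}\in(0,\infty],
\]
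and set
\[
\sigma_V=\min(1,q_V),\qquad\Omega_V=\{\xi:q_V(\xi)>1\}.
\]
Note that $\one_{\Omega_V}\le\sigma_V$.

\begin{lemma}\label{roots}
For every $\xi$ with $\eta\ne0$ we have $\sum_V\sigma_V(\xi)^2\lesssim1$.
\end{lemma}

\begin{proof}
We first show that there are $O(1)$ points $\zeta_j\in\mathbb C$, depending on $\xi$, such that
\begin{equation}\label{logder}
\frac{|h_\xi^{(i)}(s)|}{|h_\xi(s)|}\lesssim\Big(1+\sum_j|s-\zeta_j|^{-1}\Big)^i,\qquad s\in I,\quad1\le i\le d .
\end{equation}
By homogeneity and compactness, it suffices to prove this for $\xi$ in a neighborhood of a given unit vector $\xi^0\in\R^{1+d}$.

All functions $h_\xi$ are holomorphic on a fixed complex neighborhood of $I$, and $h_{\xi^0}$ is not identically zero by \eqref{nondeg}. Choose a closed rectangle $D$ in this neighborhood, with $I$ in its interior, such that $h_{\xi^0}$ has no zeros on $\partial D$. For $\xi$ near $\xi^0$, the function $h_\xi$ has a fixed number of zeros $\zeta_j$ in $D$, counted with multiplicity, and they stay away from $\partial D$. Write
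\[
h_\xi(z)=G_\xi(z)\prod_j(z-\zeta_j).
\]
The modulus of $G_\xi$ is bounded above and below on $\partial D$. By the maximum principle for $G_\xi$ and $1/G_\xi$, the same holds on $D$. Cauchy's estimates and the Leibniz rule now give \eqref{logder}.

It follows that
\[
\sigma_V(\xi)\lesssim\rho+\sum_j\frac{\rho}{\rho+\dist(V,\zeta_j)} .
\]
There are $O(1/\rho)$ intervals $V$, and they are consecutive. So each term on the right is square summable in $V$, with a uniform bound.
\end{proof}

\subsection{Construction of the centers $z_\omega$}

Assume $k\ge1$. Tile the $\eta$ space by cubes of side $1/\rho$. The letter $\omega$ denotes a nonempty intersection of one of these cubes with the annulus $\Lambda/2\le|\eta|\le2\Lambda$.

\begin{lemma}\label{center}
For each $\omega$ there is a point $z_\omega\in I$ such that
\[
\max_{1\le i\le d}\rho^i|\eta\cdot\gamma^{(i)}(s)|\gtrsim1+\frac{|s-z_\omega|}{\rho}
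\qquad\text{for all }\eta\in\omega,\ s\in I .
\]
\end{lemma}

\begin{proof}
Put $\nu(s,\eta)=\max_{1\le i\le d-1}|\eta\cdot\gamma^{(i)}(s)|$. We claim that
\begin{equation}\label{twopoint}
\nu(s,\eta)+\nu(s',\eta)\ge\tfrac12c_0|\eta|\,|s-s'|,\qquad s,s'\in I .
\end{equation}
This is clear if $\nu(s,\eta)\ge c_0|\eta|$. Otherwise \eqref{nondeg} shows that $|\eta\cdot\gamma^{(d)}|\ge c_0|\eta|/2$ on all of $I$. Then \eqref{twopoint} follows from the mean value theorem for $\eta\cdot\gamma^{(d-1)}$.

Fix $\eta_\omega\in\omega$ and let $z_\omega$ minimize $\nu(\cdot,\eta_\omega)$ over $I$. By \eqref{twopoint},
\[
\nu(s,\eta_\omega)\gtrsim\Lambda|s-z_\omega| .
\]
For $\eta\in\omega$ we have $|\eta-\eta_\omega|\lesssim1/\rho\le\Lambda\rho$, because $d\ge2$. Since $\rho^{d-1}\Lambda=1/\rho$, we obtain constants $c,C>0$ with
\[
\max_{1\le i\le d}\rho^i|\eta\cdot\gamma^{(i)}(s)|\ge\rho^{d-1}\nu(s,\eta)\ge c\,\frac{|s-z_\omega|}{\rho}-C .
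\]
By \eqref{nondeg} the left side is also at least $c_0\rho^d|\eta|\ge c_0/2$. A suitable convex combination of the two lower bounds proves the lemma.
\end{proof}

We attach to $V$ and $\omega$ the truncation length
\begin{equation}\label{tau}
\tau_{V,\omega}=\Big(1+\frac{|s_V-z_\omega|}{\rho}\Big)^{-1}.
\end{equation}
It has two properties. First, Lemma \ref{center} and the definition of $q_V$ give
\begin{equation}\label{tau1}
\frac1{\tau_{V,\omega}\,|h_\xi(s_V)|}\lesssim q_V(\xi)\qquad\text{for }\eta\in\omega .
\end{equation}
Second, lines with parameters $s_V$ and $z_\omega$ stay close for this length of time:
\begin{equation}\label{tau2}
|t|\,|\gamma(s_V)-\gamma(z_\omega)|\lesssim\rho\qquad\text{for }|t|\le\tau_{V,\omega}.
\end{equation}

\section{Outline of the proof of Theorem \ref{band}}\label{outline}

We may assume that $\widehat f$ has compact support. Then $T_sf(p)$ is a smooth function of $s$ and $p$, and $T_Kf(p)=T_{\theta(p)}f(p)$. The sets
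\[
E_V=\{p:\theta(p)\in V\}
\]
partition $\R^{1+d}$. The first estimate treats one of these sets. It is the only place where the induction hypothesis is used.

\begin{estimate}[Osculating curve]\label{osculating}
If the vertical spectrum of $F$ lies in $|\eta|\le2\Lambda$, then
\[
\|\one_{E_V}T_KF\|_2\lesssim(1+B(K))\|F\|_2 .
\]
\end{estimate}

For $k=0$ there is only one interval $V$, so this proves Theorem \ref{band} in that case. From now on $k\ge1$.

We cannot simply sum Estimate \ref{osculating} over $V$, because each frequency contributes to all of the roughly $1/\rho$ intervals. We therefore subtract the operator with the frozen parameter $s_V$. The difference is essentially supported in $\Omega_V$, and the frozen operators are estimated together.

Let $\Pi_V$ be the Fourier restriction to $\Omega_V$, and let $f_\omega$ be the Fourier restriction of $f$ to $\{\eta\in\omega\}$. Split
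\[
T_{s_V}f=L_Vf+S_Vf,\qquad S_Vf=\sum_\omega G_{V,\omega},
\]
where
\begin{equation}\label{G}
G_{V,\omega}(x,y)=\int_{|t|\le\tau_{V,\omega}}f_\omega\big(x-t,\,y-t\gamma(s_V)\big)K(t)\,dt .
\end{equation}
The long part $L_Vf$ is the corresponding sum of integrals over $|t|>\tau_{V,\omega}$. On $E_V$ we write
\begin{equation}\label{split}
T_Kf=(T_K-T_{s_V})\Pi_Vf+(T_K-T_{s_V})(1-\Pi_V)f+L_Vf+S_Vf .
\end{equation}
The last three terms satisfy the following bounds.

\begin{estimate}[Away from the zeros]\label{away}
$\|\one_{E_V}(T_K-T_{s_V})(1-\Pi_V)f\|_2\lesssim\|\sigma_V\widehat f\|_2$.
\end{estimate}

\begin{estimate}[Long part]\label{long}
$\|L_Vf\|_2\lesssim\|\sigma_V\widehat f\|_2$.
\end{estimate}

\begin{estimate}[Short part]\label{short}
$\sum_V\|\one_{E_V}S_Vf\|_2^2\lesssim\|f\|_2^2$.
\end{estimate}

These estimates imply Theorem \ref{band}. The operator $T_{s_V}$ has norm at most $1$, by \eqref{K2} with $\tau=0$. Hence Estimate \ref{osculating} and the inequality $\one_{\Omega_V}\le\sigma_V$ bound the first term of \eqref{split} in $L^2(E_V)$ by $C(1+B(K))\|\sigma_V\widehat f\|_2$. Summing over $V$ and using Lemma \ref{roots}, we get
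\begin{align*}
\|T_Kf\|_2^2&\lesssim(1+B(K))^2\int\sum_V\sigma_V(\xi)^2|\widehat f(\xi)|^2\,d\xi+\|f\|_2^2\\
&\lesssim(1+B(K))^2\|f\|_2^2 .
\end{align*}

\section{Proof of Estimates \ref{osculating} through \ref{short}}\label{proofs}

\subsection{Proof of Estimate \ref{osculating}}

Clip $\theta$ to the closure of $V$. Let $\pi$ be the Taylor polynomial of $\gamma$ of degree $d-1$ at $s_V$. Then
\[
\pi(s)=\gamma(s_V)+A_V\gamma_{d-1}(s-s_V)
\]
for a linear map $A_V\colon\R^{d-1}\to\R^d$ with $\|A_V\|\lesssim1$. Let $T_K^\pi$ be the operator \eqref{T} with $\pi$ in place of $\gamma$. By the induction hypothesis and Lemma \ref{affine},
\[
\|T_K^\pi F\|_2\lesssim(1+B(K))\|F\|_2 ,
\]
provided $L$ is small enough. The required smallness does not depend on $V$ or $\Lambda$.

On $V$ we have $|\gamma-\pi|\lesssim\rho^d=1/\Lambda$. For $0\le\lambda\le1$ put
\[
b_\lambda=\lambda\,\gamma\circ\theta+(1-\lambda)\,\pi\circ\theta .
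\]
For small $L$ we have $\Lip_y(b_\lambda)\le1/2$. The fundamental theorem of calculus gives
\[
|(T_K-T_K^\pi)F(x,y)|\lesssim\frac1\Lambda\int_0^1\!\!\int|tK(t)|\,\big|\nabla_yF(x-t,y-tb_\lambda(x,y))\big|\,dt\,d\lambda .
\]
By \eqref{fixedt} and \eqref{K1}, the $L^2$ norm of the right side is $\lesssim\Lambda^{-1}\|\nabla_yF\|_2\lesssim\|F\|_2$. \qed

\subsection{Proof of Estimate \ref{away}}

Let $F=(1-\Pi_V)f$. For $p\in E_V$, the Cauchy--Schwarz inequality gives
\[
|T_{\theta(p)}F(p)-T_{s_V}F(p)|^2\le\rho\int_V|\partial_sT_sF(p)|^2\,ds .
\]
The operator $\partial_sT_s$ has the symbol $\widehat K'(h_\xi(s))\,h_\xi'(s)$. By \eqref{K1}, its modulus is at most $q_V(\xi)/\rho$ for $s\in V$. Outside $\Omega_V$ we have $q_V=\sigma_V$. Integrating in $p$ and applying Plancherel's theorem completes the proof. \qed

\subsection{Proof of Estimate \ref{long}}

The operator $L_V$ is a Fourier multiplier. For $\eta\in\omega$ its symbol is
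\[
\big(K\one_{|t|>\tau_{V,\omega}}\big)^\wedge\big(h_\xi(s_V)\big).
\]
By \eqref{K2} and \eqref{tau1}, this is $O(\min(1,q_V(\xi)))$. \qed

\subsection{Proof of Estimate \ref{short}}

We assume $L\le1$. Let $Q$ run through a tiling of the $y$ space by cubes of side $\rho$, with centers $c_Q$. Define the weights
\[
w_V(s)=\Big(1+\frac{\dist(s,V)}{\rho}\Big)^{-2}.
\]
They satisfy $\sum_Vw_V(s)\lesssim1$, and $w_V(s)\lesssim w_V(s')$ whenever $|s-s'|\lesssim\rho$.

\emph{Step 1: separation of the frequency cubes.} We show that
\begin{equation}\label{step1}
\|\one_{E_V}S_Vf\|_2^2\lesssim\sum_\omega\int w_V(\theta(p))\,|G_{V,\omega}(p)|^2\,dp .
\end{equation}
Choose a Schwartz function $\chi$ on $\R^d$ with $|\chi|\ge1$ on $[-\frac12,\frac12]^d$ and with $\widehat\chi$ supported in the unit ball. Put $\chi_Q(y)=\chi((y-c_Q)/\rho)$.

Fix $x$, and let $\calq$ be the set of cubes $Q$ that contain a point $y$ with $\theta(x,y)\in V$. The function $\chi_QG_{V,\omega}(x,\cdot)$ has its spectrum in the $1/\rho$-neighborhood of $\omega$. These neighborhoods have bounded overlap, so Plancherel's theorem gives
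\begin{align*}
\int_{\theta(x,y)\in V}\Big|\sum_\omega G_{V,\omega}(x,y)\Big|^2dy
&\le\sum_{Q\in\calq}\int\Big|\sum_\omega\chi_Q(y)G_{V,\omega}(x,y)\Big|^2dy\\
&\lesssim\sum_\omega\int\Big(\sum_{Q\in\calq}|\chi_Q(y)|^2\Big)|G_{V,\omega}(x,y)|^2\,dy .
\end{align*}
For $Q\in\calq$, the Lipschitz condition implies $\dist(\theta(x,y),V)\lesssim|y-c_Q|+\rho$. The rapid decay of $\chi$ therefore gives
\[
\sum_{Q\in\calq}|\chi_Q(y)|^2\lesssim w_V(\theta(x,y)).
\]
Integration in $x$ proves \eqref{step1}.

\emph{Step 2: reduction to one variable.} Fix $\omega$. We show that
\begin{equation}\label{step2}
\sum_V\int w_V(\theta(p))\,|G_{V,\omega}(p)|^2\,dp\lesssim\|f_\omega\|_2^2 .
\end{equation}
Partition $\R^{1+d}$ into the infinite tubes
\[
\calt_Q=\{(x,y):y-x\gamma(z_\omega)\in Q\}.
\]
Let $\calt_Q^*$ be the tube obtained by replacing $Q$ with a concentric cube that is larger by a sufficiently large constant factor. The tubes $\calt_Q^*$ have bounded overlap.

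By \eqref{tau2}, the values of $G_{V,\omega}$ on $\calt_Q$ depend only on $F_Q=f_\omega\one_{\calt_Q^*}$. This holds for every $V$. Let $G_{V,Q}$ be the function \eqref{G} with $F_Q$ in place of $f_\omega$, so that $G_{V,Q}=G_{V,\omega}$ on $\calt_Q$.

On $\calt_Q$, the parameter $\theta$ is within $O(\rho)$ of the one-variable function
\[
\theta_Q(x)=\theta\big(x,\,c_Q+x\gamma(z_\omega)\big).
\]
The contribution of $\calt_Q$ to the left side of \eqref{step2} is therefore at most a constant times
\begin{equation}\label{tube}
\int\sum_Vw_V(\theta_Q(x))\int_{\R^d}|G_{V,Q}(x,y)|^2\,dy\,dx .
\end{equation}
The Fourier transform in $y$ satisfies
\[
\calf_yG_{V,Q}(x,\eta)=\int_{|t|\le\tau_{V,\omega}}\calf_yF_Q(x-t,\eta)\,e^{-it\eta\cdot\gamma(s_V)}K(t)\,dt .
\]
Its modulus is at most $\calc_K[\calf_yF_Q(\cdot,\eta)](x)$, which does not depend on $V$. Now use Plancherel's theorem in $y$, the bound $\sum_Vw_V\lesssim1$, and the boundedness of \eqref{K3}. They show that \eqref{tube} is at most a constant times
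\[
\iint\big|\calc_K[\calf_yF_Q(\cdot,\eta)](x)\big|^2\,dx\,d\eta\lesssim\|F_Q\|_2^2 .
\]
Summation over $Q$ proves \eqref{step2}.

Estimate \ref{short} follows from \eqref{step1}, \eqref{step2} and the identity $\sum_\omega\|f_\omega\|_2^2=\|f\|_2^2$. \qed

\medskip
This completes the proofs of Theorems \ref{band}, \ref{transfer} and \ref{main}.

\section{The maximal operator}\label{maxsection}

Theorem \ref{planar} concerns only the Hilbert kernel. For other kernels we use a weaker planar estimate, which follows from Carleson's theorem alone.

\begin{lemma}\label{window}
Let $0<l\le1$. Suppose that $K$ is admissible, is supported in $[-l,l]$, and satisfies $|\widehat K(\sigma)|\le(l^2|\sigma|)^{-1}$. Then $B(K)\lesssim1$.
\end{lemma}

\begin{proof}
Here $d=1$, $\gamma(s)=s$ and $h_\xi(s)=\xi_0+\eta s$. By Lemma \ref{LP} we may assume that the vertical spectrum of $f$ lies in the band of $\Delta_k$. Put $\Lambda=2^k$, and in this proof let
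\[
\rho=\min\big(1,(l^2\Lambda)^{-1}\big).
\]
Partition $[-1,1]$ into intervals $V$ with lengths in $[\rho/2,\rho]$, choose $s_V\in V$, and let $E_V=\{\theta\in V\}$.

We first show that
\begin{equation}\label{onecell}
\|\one_{E_V}T_KF\|_2\lesssim\|F\|_2
\end{equation}
if the vertical spectrum of $F$ lies in $|\eta|\le2\Lambda$. Clip $\theta$ to the closure of $V$. Partition the plane into strips $\calt$ of slope $s_V$ and height $l\rho$, and let $\calt^*$ be the concentric strip of height $3l\rho$. On $\calt$, the function $\theta$ is within $l\rho$ of the one-variable function $\theta_\calt(x)$ given by its values on the central line of $\calt$.

Let $T'$ be the operator \eqref{T} with the parameter $\theta_\calt$. On $\calt$ we have $T'F=T'(\one_{\calt^*}F)$. Plancherel's theorem in $y$ and \eqref{K3} therefore give
\[
\|\one_\calt T'F\|_2\lesssim\|\one_{\calt^*}F\|_2 .
\]
Interpolate linearly between $\theta$ and $\theta_\calt$, as in the proof of Estimate \ref{osculating}. Since $\int|tK(t)|\,dt\le2l$, we get
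\[
\|\one_\calt(T_K-T')F\|_2\lesssim l^2\rho\,\|\one_{\calt^*}\partial_yF\|_2 .
\]
Square summation over $\calt$ gives \eqref{onecell}, because $l^2\rho\Lambda\le1$.

If $\rho=1$, there are at most four intervals $V$ and the proof is complete. Otherwise $k\ge1$ and $|\eta|\ge\Lambda/2$. Let $\delta_V(\xi)=\dist(-\xi_0/\eta,V)$, and let $\Pi_V$ be the Fourier restriction to $\{\delta_V\le\rho\}$. These sets have bounded overlap, so \eqref{onecell} controls $\sum_V\|\one_{E_V}T_K\Pi_Vf\|_2^2$.

For $s\in V$ we have $|h_\xi(s)|\ge|\eta|\,\delta_V(\xi)$. The hypothesis on $\widehat K$ and \eqref{K1} then give
\[
|\widehat K(h_\xi(s))|+\rho\,|\partial_s\widehat K(h_\xi(s))|\lesssim\rho/\delta_V(\xi).
\]
The argument of Estimate \ref{away} yields
\[
\|\one_{E_V}T_K(1-\Pi_V)f\|_2\lesssim\|\min(1,\rho/\delta_V)\,\widehat f\|_2 .
\]
The squares of the right sides sum to $O(\|f\|_2^2)$.
\end{proof}

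\subsection{Proof of Theorem \ref{maximal}}

Pass to the form \eqref{T} as in the introduction, and let $f\ge0$. Fix a smooth $\phi\ge0$ supported in $[-1,1]$ with $\phi\ge1$ on $[-\frac12,\frac12]$. Put $\phi_j(t)=2^j\phi(2^jt)$. Each $T_{\phi_j}$ is bounded by \eqref{fixedt}, as is the average over $|t|\le1$. It therefore suffices to show that, for $m_0\ge1$,
\begin{equation}\label{goal}
\Big\|\sup_{1\le j<2^{m_0}}T_{\phi_j}f\Big\|_2\lesssim m_0^{3/2}\|f\|_2 .
\end{equation}

For $m\ge0$ and arbitrary signs, consider
\[
K=\sum_{2^m\le j<2^{m+1}}\pm(\phi_{j+1}-\phi_j).
\]
The summands are dilates of one smooth function of mean zero. Hence $|K(t)|\lesssim|t|^{-1}$ and $|K'(t)|\lesssim t^{-2}$, the integrals $\int_{|t|<r}K$ are uniformly bounded, and $|\widehat K(\sigma)|+|\sigma\widehat K'(\sigma)|\lesssim1$. These facts give \eqref{K1} and \eqref{K2} up to a constant, and Theorem \ref{carleson} bounds \eqref{K3}. With $l=2^{-2^m}$, the kernel is supported in $[-l,l]$ and satisfies $|\widehat K(\sigma)|\lesssim(l^2|\sigma|)^{-1}$. By Lemma \ref{window} and Theorem \ref{transfer},
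\[
\|T_Kf\|_2\lesssim\|f\|_2 ,
\]
uniformly in $m$ and in the signs.

We now apply the Rademacher--Menshov argument to the $2^m$ differences $T_{\phi_{j+1}}f-T_{\phi_j}f$. Every partial sum is a sum of dyadic blocks, with at most one block of each of the $m+1$ possible lengths. For each length, averaging over signs that are constant on blocks shows that the squared norms of the blocks sum to $O(\|f\|_2^2)$. Therefore
\[
\Big\|\sup_{2^m\le j<2^{m+1}}T_{\phi_j}f\Big\|_2\lesssim(m+1)\|f\|_2 .
\]
Square summation over $m<m_0$ gives \eqref{goal}, and with it the first assertion of the theorem.

For the second assertion we may dilate so that $a=1$ is allowed. Let $\lambda_i=\exp(\exp(2^i))$ for $i\ge0$. Write $f=\sum_if_i$, where $\widehat f_0$ is the restriction of $\widehat f$ to $|\xi|\le\lambda_0$, and $\widehat f_i$ is its restriction to $\lambda_{i-1}<|\xi|\le\lambda_i$ for $i\ge1$.

The averages of $|f_i|$ with $r\le1/\lambda_i$ are dominated by $\sup_{|z|\le1/\lambda_i}|f_i(p+z)|$. By the Sobolev and Bernstein inequalities, this function has $L^2$ norm $\lesssim\|f_i\|_2$. The first assertion, with $\epsilon=1/\lambda_i$, handles the remaining radii. Thus, for $\alpha>3$,
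\begin{align*}
\Big\|\sup_{0<r\le1}\frac1{2r}\int_{-r}^r|f(p-tv(p))|\,dt\Big\|_2
&\lesssim\sum_i2^{3i/2}\|f_i\|_2\\
&\le C_\alpha\Big(\int|\widehat f(\xi)|^2(\log\log(20+|\xi|))^\alpha\,d\xi\Big)^{1/2}.
\end{align*}
Schwartz functions are dense in the space defined by the last norm, and their averages converge everywhere. Almost everywhere convergence for general $f$ in this space follows. \qed

\begin{thebibliography}{CNSW}

\bibitem[B]{B} M. Bateman, \emph{Single annulus $L^p$ estimates for Hilbert transforms along vector fields}, Rev. Mat. Iberoam. 29 (2013), 1021--1069.

\bibitem[BT]{BT} M. Bateman and C. Thiele, \emph{$L^p$ estimates for the Hilbert transforms along a one-variable vector field}, Anal. PDE 6 (2013), 1577--1600.

\bibitem[Bo]{Bo} J. Bourgain, \emph{A remark on the maximal function associated to an analytic vector field}, Analysis at Urbana I, London Math. Soc. Lecture Note Ser. 137, 1989, 111--132.

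\bibitem[Ca]{Ca} A. P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. 53 (1965), 1092--1099.

\bibitem[C]{C} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966), 135--157.

\bibitem[CNSW]{CNSW} M. Christ, A. Nagel, E. M. Stein and S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. 150 (1999), 489--577.

\bibitem[CM]{CM} R. Coifman and Y. Meyer, \emph{Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires}, Ann. Inst. Fourier 28 (1978), 177--202.

\bibitem[DGTZ]{DGTZ} F. Di Plinio, S. Guo, C. Thiele and P. Zorin-Kranich, \emph{Square functions for bi-Lipschitz maps and directional operators}, J. Funct. Anal. 275 (2018), 2015--2058.

\bibitem[DP1]{DP1} F. Di Plinio and I. Parissis, \emph{Maximal directional singular integrals}, arXiv:2610.02483.

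\bibitem[DP2]{DP2} F. Di Plinio and I. Parissis, \emph{Directional maximal functions along algebraic curves}, arXiv:2611.15517.

\bibitem[G]{G} S. Guo, \emph{Hilbert transform along measurable vector fields constant on Lipschitz curves: $L^2$ boundedness}, Anal. PDE 8 (2015), 1263--1288.

\bibitem[GT]{GT} S. Guo and C. Thiele, \emph{Hilbert transforms along Lipschitz direction fields: a lacunary model}, Mathematika 63 (2017), 351--363.

\bibitem[HL]{HL} M. Hsu and V. Lie, \emph{On the resonant Carleson--Radon transform in all dimensions. The degree one resonant case}, arXiv:2606.27219.

\bibitem[LMP]{LMP} I. \L aba, A. Marinelli and M. Pramanik, \emph{On the maximal directional Hilbert transform}, Anal. Math. 45 (2019), 535--568.

\bibitem[LL1]{LL1} M. Lacey and X. Li, \emph{Maximal theorems for the directional Hilbert transform on the plane}, Trans. Amer. Math. Soc. 358 (2006), 4099--4117.

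\bibitem[LL2]{LL2} M. Lacey and X. Li, \emph{On a conjecture of E. M. Stein on the Hilbert transform on vector fields}, Mem. Amer. Math. Soc. 205 (2010), no. 965.

\bibitem[O]{O} OpenAI, \emph{A uniform Hilbert transform estimate for Lipschitz directions}, preprint, September 25, 2026, \texttt{github.com/openai/math}.

\bibitem[PS]{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007), 61--103.

\bibitem[Sj]{Sj} P. Sj\"olin, \emph{Convergence almost everywhere of certain singular integrals and multiple Fourier series}, Ark. Mat. 9 (1971), 65--90.

\bibitem[St]{St} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem[SS]{SS} E. M. Stein and B. Street, \emph{Multi-parameter singular Radon transforms III: real analytic surfaces}, Adv. Math. 229 (2012), 2210--2238.

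\bibitem[ZK]{ZK} P. Zorin-Kranich, \emph{Maximal polynomial modulations of singular integrals}, Adv. Math. 386 (2021), 107832.

\end{thebibliography}

\end{document}
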